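\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Lem}{Lemma}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}

\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\title{Isomorphism of hyperbolic groups is elementary recursive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A decision problem is called {\em elementary recursive} if it can be solved in time bounded by a tower of exponentials of fixed height. By work of Sela, Dahmani--Groves and Dahmani--Guirardel, the isomorphism problem for hyperbolic groups is decidable, but their algorithms come with no bound on the running time. We show that two Dehn presentations of the same group are related by mutually inverse isomorphisms of elementary length. It follows that the isomorphism problem for hyperbolic groups, given by Dehn presentations, is elementary recursive. There is no restriction on torsion or on the number of ends.
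\end{abstract}

\maketitle

\section{Introduction and preliminaries}\label{sec:ip}

A finite group presentation is a {\em Dehn presentation} if every non-empty reduced word representing the identity contains more than half of a cyclic conjugate of a relator or of its inverse. The groups having such a presentation are exactly the hyperbolic groups \cite[III.$\Gamma$.2]{BH}. Familiar examples are the $C'(1/6)$ presentations and the one-relator presentations whose relator is a cyclically reduced proper power. Sela \cite{Sela} solved the isomorphism problem for rigid torsion-free hyperbolic groups, Dahmani and Groves \cite{DGr} for all torsion-free ones, and Dahmani and Guirardel \cite{DGu} in general.

What is the complexity of this problem? The algorithms just mentioned run unbounded searches, whose termination rests on limiting arguments involving $\mathbb R$-trees. To the best of our knowledge, not even a primitive recursive bound was known. Explicit bounds do exist for special classes, such as virtually free groups \cite{SW} and generic one-relator groups \cite{KSS}, and for the auxiliary problem of solving equations in a fixed hyperbolic group \cite{CE}. For the homeomorphism problem of closed oriented $3$-manifolds, the passage from decidable to elementary recursive was made by Kuperberg \cite{Ku}. We make it here for all hyperbolic groups.

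The {\em size} of a presentation is the number of generators plus the total length of the relators. For a homomorphism $\phi$ between groups with given generators, $\|\phi\|$ is the greatest length of the image of a generator. A function is {\em elementary} if it is dominated by a tower of exponentials of fixed height.

\begin{Thm}\label{thm:main}
There is an elementary function $B$ with the following property. If $G$ and $H$ are isomorphic groups given by Dehn presentations of size at most $n$, then there is an isomorphism $\phi:G\to H$ with $\|\phi\|,\|\phi^{-1}\|\leq B(n)$. Hence one can decide in elementary time whether two Dehn presentations define isomorphic groups.
\end{Thm}

The proof occupies Section~\ref{sec:result}, and Section~\ref{sec:comments} contains some remarks. The plan comes from the proof by Gould, Hartmann and Ru\v{s}kuc that free monoids are coherent \cite{GHR}. They factorise a long word into short pieces in such a way that every partial product is equivalent to one of finitely many short words. Two partial products are then equivalent, and what lies between them can be deleted. We factorise a long isomorphism into short pieces in such a way that every intermediate stage is a small presentation of the group, and then delete in the same manner.

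To construct the factorisation we borrow several other ideas. These are the canonical representatives of Rips and Sela \cite{RS95}, the quotient complexes of Dunwoody \cite{Du} and Delzant \cite{De}, and Plandowski's method \cite{Pl} of cutting words at the occurrences of a few marked factors. Periodic stretches are removed by Dehn twists, as in the shortening argument of \cite{RS94}.

We now fix some conventions. A quantity is {\em bounded} if it is at most an elementary function of the parameter $n$ in the statement at hand, the function being independent of all other data. We may thus apply a lemma with a bounded number in place of $n$, and we may multiply boundedly many numbers that have a common bound. We say that a group is {\em $n$-hyperbolic} if it comes with at most $n$ generators and its Cayley graph satisfies
\[
(x\cdot z)_v\geq \min\{(x\cdot y)_v,(y\cdot z)_v\}-n,
\]
where $(x\cdot y)_v=\frac12(d(v,x)+d(v,y)-d(x,y))$. The following facts are standard, and their usual proofs give the stated bounds. See \cite[III.H and III.$\Gamma$]{BH}, and \cite{BHo} for (H3).

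\begin{itemize}
\item[(H1)] A group with a Dehn presentation of size $n$ is $\delta$-hyperbolic for a bounded $\delta$. The same holds for a group with boundedly many generators that embeds quasi-isometrically, with bounded constants, in an $n$-hyperbolic group. An $n$-hyperbolic group has a presentation of bounded size on its given generators.
\item[(H2)] Every finite subgroup of an $n$-hyperbolic group is conjugate into a ball of bounded radius about $1$. In particular, its order is at most a bounded number $c$.
\item[(H3)] Two conjugate tuples of bounded total length in an $n$-hyperbolic group are conjugate by an element of bounded length.
\item[(H4)] An element $u$ of infinite order in a hyperbolic group lies in a unique maximal virtually cyclic subgroup $V(u)$. This subgroup is its own normaliser, contains the centraliser of each non-trivial power of $u$, and maps with finite kernel onto $\mathbb Z$ or $D_\infty$.
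\end{itemize}

We use Bass--Serre theory \cite{Serre} freely. By a {\em splitting} of a group we always mean an action on a tree with finite edge stabilisers, no inversions and no fixed vertex. By Stallings' theorem, a finitely generated group has a splitting exactly when it has more than one end.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:result}

We begin with the deletion argument, for which presentations are best regarded as graphs.

\begin{Def}\label{def:graph}
A {\em $G$-graph} is a connected graph on which $G$ acts without inversions. It has {\em size at most $M$} if its vertex stabilisers have order at most $M$, it has at most $M$ orbits of edges, and its fundamental group is normally generated by at most $M$ orbits of closed paths of length at most $M$. An {\em $M$-map} between graphs is a map of vertex sets taking adjacent vertices to vertices at distance at most $M$.
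\end{Def}

A map $f$ is {\em $\alpha$-equivariant}, where $\alpha\in\Aut(G)$, if $f(gv)=\alpha(g)f(v)$. Suppose that an equivariant continuous map into a $G$-graph takes each edge to a path passing through at most $M$ vertices. Orient the target invariantly, and move the image of each vertex back to the start of the edge containing it. This gives an equivariant $(M+2)$-map, and we make this adjustment without further mention.

\begin{Lem}\label{lem:delete}
{\rm(i)} Let $v$ be a vertex of a $G$-graph of size at most $M$. Then $G$ has a presentation of size polynomial in $M$, whose generators move $v$ by at most $2M+1$, and in which each $g\in G$ has length at most $2d(v,gv)+1$.

{\rm(ii)} Let $A\leq\Aut(G)$ have index at most $n$. Let $Z_0\to Z_1\to\dots\to Z_k\to U$ be equivariant $n$-maps, where $Z_1,\dots,Z_k$ are $G$-graphs of size at most $n$. Then for some $\alpha\in A$ there is an $\alpha$-equivariant $M$-map $Z_0\to U$ with $M$ bounded, independently of $k$.
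\end{Lem}

\begin{proof}
(i) The lifts of the elements of $G$ to the universal cover of the graph form the fundamental group $\tilde G$ of the quotient graph of finite groups. Present $\tilde G$ in the standard way, using a lift of a maximal tree through $v$ and the multiplication tables of the vertex groups. Then $G$ is obtained by adding at most $M$ relators, each of length at most $2M+1$.

(ii) The graph of groups and the relators in (i) determine the group together with its action. Hence the $G$-graphs of size at most $n$ fall into boundedly many classes under isomorphisms that are $\alpha$-equivariant for some $\alpha\in\Aut(G)$. Requiring $\alpha\in A$ multiplies the number of classes by at most $n$. If $Z_i$ and $Z_j$ lie in the same class, where $1\leq i<j$, we compose the map into $Z_i$ with the isomorphism $Z_i\to Z_j$ and delete the maps in between. Repeating this leaves a chain of bounded length, whose composite is as required.
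\end{proof}

From here to the end of Lemma~\ref{lem:dich} we fix an $n$-hyperbolic group $H$, a point $o\in H$, and a subgroup $G\leq H$ with a presentation $\langle X\mid R\rangle$ of size at most $n$. Nothing is assumed about the lengths in $H$ of the elements of $X$. We suppose that all relators have length three, which can always be arranged at linear cost by adding generators. Let $K$ be the universal cover of the presentation complex. Its vertex set is $G$, and $G$ acts freely on it, with at most $n$ orbits of corners of triangles.

Let $\Gamma$ be the graph whose vertices are the elements of $H$ and the non-empty subsets of $H$ of diameter at most $90n$. The {\em points} of a vertex are the element itself in the first case, and the members of the subset in the second. Distinct vertices are adjacent if their points together have diameter at most $90n$. The group $H$ acts on $\Gamma$ with stabilisers of order at most $c$.

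The next lemma is a form of the main construction of \cite{RS95}; see also \cite{De}. We prove it in order to make the constants visible.

\begin{Lem}\label{lem:paths}
There is a bounded integer $D\geq1$ for which the following holds. To each oriented edge $e$ of $K$, from $g$ to $g'$, one can assign an injective edge path $p(e)$ in $\Gamma$ from $go$ to $g'o$, compatibly with the action of $G$ and with reversal, so that:

{\rm(i)} the two paths leaving any corner of a triangle have an equivariantly chosen common initial subpath, the {\em band} at that corner, and the path of each side consists of one band, then at most $D$ steps, then the reverse of another band;

{\rm(ii)} if $p(e)$ starts at $x$, and $u,u'$ are points of its $i$th and $j$th vertices with $i\leq j$, then
\[
d(u,u')\leq d(x,u')-d(x,u)+90n,
\]
and if $j-i\geq D$ then $d(x,u')-d(x,u)>180n$.
\end{Lem}

\begin{proof}
For $v,x,y\in H$ put $q_v(x,y)=2^{-(x\cdot y)_v/n}$ if $x\neq y$, and $q_v(x,x)=0$. Then $q_v(x,z)\leq2\max\{q_v(x,y),q_v(y,z)\}$. By Frink's lemma \cite{Fr}, the infimum $\rho_v(x,y)$ of the sums of $q_v$ along chains from $x$ to $y$ is a metric with $q_v/4\leq\rho_v\leq q_v$. For $x\neq y$ and $\tau\in(1/8,1/4)$ put
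\[
C(x,y)=\{v\in H:\rho_v(x,y)>\tau\}.
\]
This set contains the vertices of any geodesic $[x,y]$. Each of its points $v$ satisfies $(x\cdot y)_v<3n$, and so lies within $5n$ of $[x,y]$. It therefore has boundedly many points at any given distance from $x$, and for $u,w\in C(x,y)$ we have
\begin{equation}\label{eq:thin}
d(u,w)\leq|d(x,u)-d(x,w)|+20n,\qquad 0\leq d(x,u)+d(u,y)-d(x,y)<6n.
\end{equation}

We first choose $\tau$. Consider a corner of a triangle whose vertices map to $x,y,z\in H$, where $x$ is the image of the corner and $x\neq y,z$. If $d(x,v)\leq(y\cdot z)_x-j$, then $(y\cdot z)_v\geq j$, whence
\[
|\rho_v(x,y)-\rho_v(x,z)|\leq\rho_v(y,z)\leq2^{-j/n}.
\]
So the values of $\tau$ for which $v$ lies in just one of $C(x,y)$ and $C(x,z)$ form a set of measure at most $2^{-j/n}$. Sum this over the orbits of corners and over the points $v$ within $5n$ of $[x,y]\cup[x,z]$ with $d(x,v)\leq(y\cdot z)_x-k$. For a suitable bounded $k$ the sum is less than $1/8$. We can therefore fix $\tau$ so that, at every such corner, $C(x,y)$ and $C(x,z)$ agree on the ball about $x$ of radius $r=\lfloor(y\cdot z)_x\rfloor-k$.

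Next we turn $C=C(x,y)$ into a path. For $u\in C$ consider the points $w\in C$ with $d(u,w)>30n$. Let $h(u)$ be the number of these with $d(x,w)<d(x,u)$, minus the number with $d(x,w)>d(x,u)$. By \eqref{eq:thin}, exchanging $x$ and $y$ changes the sign of $h$. Moreover
\begin{equation}\label{eq:mono}
d(x,u')>d(x,u)+30n\quad\text{implies}\quad h(u')>h(u),
\end{equation}
since on passing from $u$ to $u'$ the first set of points grows strictly and the second does not grow. Call the non-empty level sets of $h$ {\em slices}. An edge whose ends map to $x\neq y$ is assigned the sequence consisting of $x$, the slices in increasing order, and $y$. If $x=y$ it is assigned the trivial path.

By \eqref{eq:mono}, and because $C$ contains a geodesic, $d(x,\cdot)$ varies by at most $60n+1$ on two consecutive terms of the sequence. By \eqref{eq:thin} the sequence is thus a path in $\Gamma$. The first assertion of (ii) follows from \eqref{eq:thin} and \eqref{eq:mono}. For the second, \eqref{eq:mono} shows that all points $w$ of the slices between $u$ and $u'$ satisfy
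\[
d(x,u)-30n\leq d(x,w)\leq d(x,u')+30n.
\]
So there are boundedly many such slices whenever $d(x,u')-d(x,u)$ is bounded.

It remains to define the bands. At a corner as above, the band is trivial if $r<60n$; it is also trivial if $x\in\{y,z\}$. Otherwise let $u\in[x,y]$ satisfy $d(x,u)=r-60n$. On the ball of radius $r-30n$ about $x$, the functions $h$ belonging to $C(x,y)$ and $C(x,z)$ differ by a constant. By \eqref{eq:mono} this ball contains the slice of $u$ and all earlier slices, on both sides. Hence the two paths agree up to the slice of $u$, and we end the band there. Since $(y\cdot z)_x+(x\cdot z)_y=d(x,y)$, it follows from \eqref{eq:thin} and \eqref{eq:mono} that the two bands on a side do not overlap and that their ends are a bounded distance apart. By the previous paragraph they are separated by boundedly many steps.
\end{proof}

We regard the $1$-skeleton $K_1$ of $K$ as a metric graph in which each edge $e$ is parametrised by $p(e)$, loops with trivial path being contracted. Put
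\[
m=c!\,D,\qquad E=10^{n+2}\,n!\,m\,(c+D).
\]
A subpath $(v_0,\dots,v_s)$ of some $p(e)$ is {\em repetitive} if there are $z\in G$ and $\pi\geq1$ such that $s\geq E\pi$ and $zv_i=v_{i+\pi}$ for $0\leq i\leq s-\pi$. Let $\Lambda$ be the greatest length of a repetitive subpath, or $0$ if there is none.

\begin{Def}\label{def:Y}
Let $L\geq1$ be an integer. At each corner whose band has length $b\geq2L$, identify the initial segments of length $b-L$ of the two sides. Denote the resulting quotient of $K_1$ by $Y_L$. The last $2L$ steps of such a band, read in either direction, form an {\em $L$-marker}. An {\em $L$-cut} is a vertex of $K$, or a point of an edge $e$ at the centre of an occurrence of an $L$-marker in $p(e)$.
\end{Def}

The markers form at most $2n$ orbits. The identified segments end at cuts, and the identifications take cuts to cuts, because the two paths agree for a further $L$ steps. So $Y_L$ is a $G$-graph, whose vertices we take to be the images of the cuts and of the midpoints between consecutive cuts. There are natural equivariant maps $Y_{2L}\to Y_L\to\Gamma$. In particular, stabilisers in $Y_L$ have order at most $c$.

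The parts of the boundary of a triangle that are not identified at its own corners form a closed path in $Y_L$, which we call a {\em polygon}. Each of its three sides has length at most $D+4L$. Since we have only identified paths with a common initial point, $\pi_1(K_1)\to\pi_1(Y_L)$ is onto. Hence the polygons normally generate $\pi_1(Y_L)$, and contracting all the edges that lie on polygons produces a tree $T_L$ with finite edge stabilisers.

Either $T_L$ is a splitting, or $G$ fixes one of its vertices. In the second case let $Z_L\subseteq Y_L$ be the preimage of a fixed vertex. Contracting the branches attached to $Z_L$ gives an equivariant retraction $Y_L\to Z_L$, which is a $1$-map.

\begin{Lem}\label{lem:small}
Suppose that $L\geq\Lambda$ or $L=1$. Then any segment of length at most $D+8L$ in an edge of $K$ contains boundedly many $L$-cuts. If $Z_L$ is defined, then it has bounded size.
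\end{Lem}

\begin{proof}
The first assertion is clear for $L=1$. Let $L\geq\Lambda$, and suppose that two markers in the same orbit occur in $p(e)$ with centres a distance $\pi$ apart, where $1\leq\pi\leq2L$. Their union has length $2L+\pi>\Lambda$, so is not repetitive. Hence $\pi>2L/E$, and the first assertion follows. Each polygon thus has boundedly many edges. The polygons in $Z_L$ contain all its edges and normally generate its fundamental group, which gives the second assertion.
\end{proof}

We now deal with repetitive subpaths. Let $A\leq\Aut(G)$ have index at most $n$. Say that $(X,o)$ is {\em $A$-minimal} if
\[
\sum_{x\in X}d(o,xo)\leq\sum_{x\in X}d(o',\alpha(x)o')\qquad\text{for all }\alpha\in A,\ o'\in H.
\]

\begin{Lem}\label{lem:twist}
Suppose that $(X,o)$ is $A$-minimal and that $0<\Lambda\leq L$. Then there is an equivariant continuous map from $Y_L$ to a splitting of $G$ which multiplies lengths by at most $6\cdot10^n/\Lambda$. Here the edges of the splitting are given length $1/2$.
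\end{Lem}

\begin{proof}
Take a repetitive subpath of length $\Lambda$, with its $z$ and $\pi$. As the path is injective and $E>c$, the element $z$ has infinite order. Extend the subpath to a bi-infinite path which $z$ shifts by $\pi$ steps. Call the $G$-translates of this path, and their reverses, {\em lines}. Each line is shifted forwards by $\pi$ steps by some conjugate $u$ of $z^{\pm1}$, and we call $u^m$ its {\em label}.

Suppose that two lines, shifted by $u$ and $u'$, share a segment of length $c\pi$. The elements $u'^{-i}u^i$, for $0\leq i\leq c$, fix its first vertex, so two of them coincide. Hence $u^i=u'^i$ for some $1\leq i\leq c$. The lines are therefore equal and so are their labels. In particular, labels are well defined.

We also note that
\begin{equation}\label{eq:labels}
\text{if $y=u^m$ and $y'=u'^m$ are labels and $V(y)=V(y')$, then $y'=y^{\pm1}$.}
\end{equation}
Indeed, by (H4) the element $u'$ is conjugate to $u^{\pm1}$ within $V(y)$. So for a suitable sign all the elements $u'^iu^{\mp i}$ lie in one finite subgroup. As before, $u'^i=u^{\pm i}$ for some $1\leq i\leq c$.

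We next construct a tree. A {\em run} of a path is a maximal subpath, of length at least $c\pi$, that is a segment of a line. Distinct runs overlap in fewer than $c\pi$ steps, and runs of the paths $p(e)$ have length at most $\Lambda$. Each band has at most one run containing its last $c\pi$ steps, and these {\em terminal} runs have at most $n$ different lengths $s$. By Dirichlet's theorem there is an integer $1\leq q\leq10^n$ such that $qs/\Lambda$ is within $1/10$ of an integer for all these $s$. Put $f(s)=\lfloor qs/\Lambda+1/2\rfloor$ for $s\geq0$. Then $f(\Lambda)=q$, and
\begin{equation}\label{eq:f}
f(s)\neq0\quad\text{implies}\quad s\geq\frac{\Lambda}{2q}\geq50c\pi,\qquad f(s)\leq\frac{2qs}{\Lambda},\qquad n!\,m\pi f(s)\leq\frac{s}{50}.
\end{equation}

Let $F$ be the free group generated by symbols $[y]$, one for each label $y$, subject only to $[y^{-1}]=[y]^{-1}$. The group $G$ acts on $F$ by ${}^g[y]=[gyg^{-1}]$. For a path $p$ let $\omega(p)\in F$ be the ordered product of the elements $[y]^{f(s)}$ over the runs of $p$, where $y$ is the label and $s$ the length of the run.

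Write the path of a side of a triangle as $p'wp''$, as in Lemma~\ref{lem:paths}(i). We claim that $\omega(p'wp'')=\omega(p')\omega(p'')$. A run contained in $p'$ or in $p''$ contributes equally to both sides. Any other run has length $s'+s''+t$ with $0\leq t\leq2c\pi+D$. Here $s'$ is the length of its intersection with $p'$ if that is the terminal run of $p'$, and is $0$ otherwise; and $s''$ is defined likewise. Since $qt/\Lambda\leq1/10$, we have $f(s'+s''+t)=f(s')+f(s'')$, and the claim follows.

Consequently the product of the elements $\omega(p(e))$ around any triangle is trivial. Their product along an edge path of $K$ from $1$ to $g$ thus depends only on $g$; call it $\omega(g)$. We have $\omega(gh)=\omega(g)\,{}^g\omega(h)$, so $g*v=\omega(g)\,{}^gv$ defines an action of $G$ on the Cayley tree $T$ of $F$. Give the edge from $v$ to $v[y]$ the label $y$. Then $g$ takes edges labelled $y$ to edges labelled $gyg^{-1}$.

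Map $K_1$ equivariantly to $T$ by sending $g$ to $\omega(g)$, crossing the $f(s)$ edges belonging to a run at constant speed during its middle third, and standing still elsewhere. By \eqref{eq:f} the middle thirds concerned are disjoint, and the speed is at most $6q/\Lambda$. As $L\geq\Lambda$, a run beginning before position $b-L$ of a band of length $b$ ends before position $b$. It is therefore a run of both sides, and our map factors through $Y_L$.

Subdivide the edges of $T$ and contract those with infinite stabiliser. If the result is a splitting, we are done. Otherwise, $G$ being infinite, $T$ has an invariant subtree $T'$ all of whose edges have infinite stabilisers. We shall show that this contradicts minimality.

First, each edge of $T'$, from $v$ to $v[y]$ say, is fixed by its own label $y$. Its pointwise stabiliser is infinite and centralises $y$, so contains some $y^k$ with $k\geq1$. By (H4) and \eqref{eq:labels}, every edge fixed by $y^k$ has label $y^{\pm1}$. The fixed subtree of $y^k$ is thus the line through the vertices $v[y]^i$. The element $y$ preserves this line and its orientation, so acts on it as a translation of finite order, that is, trivially.

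For a vertex $v$ of $T$ and $i\in\mathbb Z$ define
\[
\theta_{v,i}(g)=y_1^i\cdots y_r^i\,g,
\]
where $y_1,\dots,y_r$ are the labels along a path from $v$ to $g*v$. This is an endomorphism of $G$, and changing $v$ composes it with an inner automorphism. Take $v\in T'$, use geodesic paths, and put $P_k=y_1^i\cdots y_k^i$. As $y_k$ fixes the initial vertex of the $k$th edge, $\theta_{v,i}(y_k)=P_{k-1}y_kP_{k-1}^{-1}$. Therefore
\[
\theta_{v,i}(\theta_{v,j}(g))=\Big(\prod_{k=1}^rP_{k-1}y_k^jP_{k-1}^{-1}\Big)P_r\,g=\theta_{v,i+j}(g).
\]
So $\theta_{v,1}$ is an automorphism, and its power $\theta_{v,-n!}$ lies in $A$. Hence $\theta=\theta_{1,-n!}$ is an element of $A$ followed by an inner automorphism.

Let $x\in X$, and let $e$ be the corresponding edge from $1$ to $x$. Suppose that $p(e)$ has $k$ runs with $f\neq0$, having labels $y_1,\dots,y_k$ and lengths $s_1,\dots,s_k$. Put $t_i=y_i^{\,n!f(s_i)}$, so that $\theta(x)=t_1^{-1}\cdots t_k^{-1}x$. The element $t_i$ shifts the $i$th run by at least $D$ steps and, by \eqref{eq:f}, by at most $s_i/50$ steps. So there are points $a_i$ and $b_i=t_ia_i$ of two vertices in the middle third of this run, at least $D$ steps apart. Put $b_0=o$ and $a_{k+1}=xo$. If $k\geq1$, the triangle inequality and Lemma~\ref{lem:paths}(ii) give
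\begin{align*}
d(o,\theta(x)o)&\leq\sum_{i=0}^kd(b_i,a_{i+1})\\
&\leq d(o,xo)-\sum_{i=1}^k\big(d(o,b_i)-d(o,a_i)\big)+90n(k+1)<d(o,xo).
\end{align*}
If $k=0$ then $\theta(x)=x$. Since $f(\Lambda)\neq0$, some $x$ has $k\geq1$. This contradicts the $A$-minimality of $(X,o)$.
\end{proof}

We can now carry out the factorisation.

\begin{Lem}\label{lem:dich}
Let $A\leq\Aut(G)$ have index at most $n$. Then at least one of the following holds:

{\rm(a)} $G$ has a splitting with a vertex that every $x\in X$ moves a bounded distance;

{\rm(b)} there are $\alpha\in A$ and $o'\in H$ such that $d(o',\alpha(x)o')$ is bounded for all $x\in X$.
\end{Lem}

\begin{proof}
Both statements are unaffected by applying an element of $A$ to $X$; in (a) we twist the action accordingly. So we may assume that $(X,o)$ is $A$-minimal.

Let $L_0$ be the least power of $2$ with $L_0\geq\max\{\Lambda,1\}$. When $L$ is a sufficiently large power of $2$, the graph $Y_L$ is just $K_1$ with its edges halved. Starting from such a value, halve $L$ repeatedly, stopping as soon as $T_L$ is a splitting or $L=L_0$. An edge of $Z_{2L}$ is the image of a segment of length at most $D+8L$. By Lemma~\ref{lem:small}, each map $Z_{2L}\to Y_L$ met in this process is an $M$-map and each $Z_L$ has size at most $M$, for a single bounded $M$. Composing with the retractions, we obtain a chain of $M$-maps from the Cayley graph of $(G,X)$ through the successive graphs $Z_L$.

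We end the chain in one of three ways. If we stopped because $T_L$ is a splitting, then we end with the map through $Y_L$ to $T_L$. Otherwise $Z_{L_0}$ is defined, and its edges have length at most $D+4L_0$. If $\Lambda>0$ then $L_0<2\Lambda$, so Lemma~\ref{lem:twist} maps $Z_{L_0}$ to a splitting, taking edges to paths of bounded length. If $\Lambda=0$ then $L_0=1$, and the map from $Z_1$ to the subdivision of $\Gamma$ takes edges to paths of bounded length.

Now apply Lemma~\ref{lem:delete}(ii). For some $\alpha\in A$, all the elements $\alpha(x)$ move one vertex of the final graph a bounded distance. In the first two cases we twist the splitting by $\alpha$ to obtain (a). In the third case we obtain (b).
\end{proof}

To control inverses we use the pigeonhole principle a second time.

\begin{Lem}\label{lem:inverse}
Let $G$ be one-ended and $n$-hyperbolic, and let $\beta\in\Aut(G)$ satisfy $\|\beta\|\leq n$. Then $\|\beta^{-1}\|$ is bounded.
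\end{Lem}

\begin{proof}
After a bounded change of generators, $G$ has a presentation $\langle X\mid R\rangle$ of bounded size with relators of length three. For $k\geq0$ construct $Y_1$ from $H=G$, $o=1$ and the generators $\beta^k(X)$. As $G$ has no splitting, $Z_1$ is defined, and by Lemma~\ref{lem:small} its size is bounded independently of $k$. Let $S_k$ be the generating set given by Lemma~\ref{lem:delete}(i), based at the vertex of $Z_1$ to which $1$ retracts. Mapping to $\Gamma$, we see that $S_k$ is conjugate into a ball whose radius is bounded independently of $k$. Hence there are bounded $k<l$ and some $g\in G$ with $S_l=gS_kg^{-1}$.

For bounded $k$ the elements of $\beta^k(X)$ have bounded length. By Lemma~\ref{lem:paths}(ii) so do the paths $p(e)$, and thus $K_1$ has a bounded number $W$ of orbits of points at half-integer positions. The preimage in $K_1$ of a vertex of $Y_1$ has at most $cW$ points, and any two of them are linked by identifications made within single triangles. These preimages therefore have bounded diameter, and $K_1\to Y_1$ is a quasi-isometry with bounded constants. So is the retraction to $Z_1$, since $Y_1/G$ has bounded diameter. It follows that the elements of $S_k$ and of $\beta^k(X)$ are words of bounded length in each other. The same holds for $l$.

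For $x\in X$, the element $g\beta^k(x)g^{-1}$ is thus a bounded word in $\beta^l(X)$. Applying $\beta^{-k-1}$, we find an inner automorphism $\gamma$ such that each $\gamma\beta^{-1}(x)$ is a bounded word in $\beta^{l-k-1}(X)$. So $\|\gamma\beta^{-1}\|$ is bounded, and hence so is $\|\gamma\|$. By (H3), $\gamma$ is conjugation by an element of bounded length, and the result follows.
\end{proof}

This settles the one-ended case, in the slightly stronger form needed below.

\begin{Cor}\label{cor:one}
Let $\psi:G\to H$ be an isomorphism of one-ended $n$-hyperbolic groups. Then there is an isomorphism $\phi:G\to H$, with $\|\phi\|$ and $\|\phi^{-1}\|$ bounded, whose restriction to each finite subgroup is conjugate in $H$ to that of $\psi$.
\end{Cor}

\begin{proof}
Identify $G$ with $H$ by means of $\psi$. By (H2) there are boundedly many conjugacy classes of tuples listing without repetition the elements of a finite subgroup. The kernel $A$ of the action of $\Aut(G)$ on these classes therefore has bounded index. Alternative (a) of Lemma~\ref{lem:dich} is impossible, and (b) gives an isomorphism $\phi(x)=o'^{-1}\alpha(x)o'$ of bounded norm with the required restrictions. By symmetry there is an isomorphism $\phi':H\to G$ of bounded norm. Now $\phi^{-1}=(\phi'\phi)^{-1}\phi'$, and Lemma~\ref{lem:inverse} applies.
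\end{proof}

We turn to groups with more than one end. The fundamental group of a graph of groups is given the generators of the vertex groups together with the stable letters outside a maximal tree. An isomorphism is {\em short} if both it and its inverse have bounded norm.

\begin{Lem}\label{lem:dun}
Let $G$ be $n$-hyperbolic. Then there is a short isomorphism from $G$ to the fundamental group of a graph of groups with boundedly many edges and finite edge groups, in which each vertex group is finite or one-ended, is $\delta$-hyperbolic for a bounded $\delta$, and has the images of the incident edge groups among its generators.
\end{Lem}

\begin{proof}
Let $G_0\leq G$ have more than one end, and a presentation $\langle X_0\mid R_0\rangle$ of size $M$ with relators of length three. Until further notice, bounds may depend on $M$ as well as $n$. We first show that alternative (a) of Lemma~\ref{lem:dich} holds for $G_0$.

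Write $G_0=G_1*_CG_2$ non-trivially, or $G_0=\langle G_1,s\mid s^{-1}Cs=C'\rangle$, with $C$ finite. For the present purpose we may conjugate $G_0$ so that $C$ lies in the ball of (H2). Let
\[
H=\langle G,t\mid ta=at\ (a\in C)\rangle.
\]
With $C$ added to the generators, the Cayley graph of $H$ is a tree of copies of that of $G$, joined along sets of bounded diameter. So $H$ is $\delta$-hyperbolic for a bounded $\delta$. For $N\geq1$ map $G_0$ to $H$ by the inclusion on $G_1$, together with conjugation by $t^N$ on $G_2$, or with $s\mapsto t^Ns$. This map is injective, as one sees by killing $t$. By Britton's lemma, an element that fixes no vertex of the tree of $G_0$ acquires translation length at least $N$ in the tree of $H$.

Suppose that (b) holds for this copy of $G_0$, with $N$ more than twice the bound in (b). Then the elements of $\alpha(X_0)$ and their pairwise products each fix a vertex of the tree of $G_0$. By \cite[I.6.5]{Serre} so does $G_0$, which is false. Hence (a) holds, for a splitting $T$ and a vertex $v$, say.

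Next we replace $T$ by a splitting whose vertex groups have small presentations, in the manner of \cite{Du,De}. Let $K$ be the complex associated with $\langle X_0\mid R_0\rangle$. Divide each edge of $K$, from $g$ to $g'$, into $2d(gv,g'v)+1$ segments, alternately {\em neutral} and {\em crossing}, starting with a neutral one. Map it to $[gv,g'v]$ by sending neutral segments to vertices and crossing segments to edges. At a corner where the two geodesics share exactly $b$ edges, identify the first $2b$ segments of the two sides. Halving all edges of the quotient gives a $G_0$-graph $Y$ mapping equivariantly to $T$.

Its stabilisers are finite: the vertices of $K$ are identified with nothing else, and all other identifications respect the associated edges of $T$. As in Lemma~\ref{lem:inverse}, the map from the Cayley graph of $G_0$ to $Y$ is a quasi-isometry with bounded constants. Each triangle leaves a polygon made of just three neutral segments, and these polygons normally generate $\pi_1(Y)$. Contracting them gives a tree $T_Y$, which maps equivariantly to $T$ and so is a splitting. Each vertex group of $T_Y$ acts on the corresponding subgraph of $Y$, which has size at most $6(M+c)$ and is a retract of $Y$.

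By Lemma~\ref{lem:delete}(i), the vertex groups of $T_Y$ have presentations of size polynomial in $M+c$. Choose a fundamental domain near the base vertex of $Y$. This expresses $G_0$ as the fundamental group of a graph of groups with boundedly many edges. Word length in $X_0$, word length in the new generators, and word length within a vertex group all agree up to bounded factors, since each is comparable with displacement in $Y$.

Starting from $G$, we apply this procedure to every vertex group with more than one end, and repeat. To bound the depth of the recursion we use a form of Linnell's argument \cite{Li}. Put $\eta(P)=b_1^{(2)}(P)-1/|P|$, where $b_1^{(2)}$ is the first $L^2$-Betti number. Then $\eta(G)\leq n$, and $\eta(P)\geq0$ for infinite $P$. For a finite graph of finitely generated groups with finite edge groups and fundamental group $P$, the Mayer--Vietoris sequence \cite[Chapter 6]{Lu} gives
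\[
\eta(P)=\sum_w\eta(P_w)+\sum_e1/|P_e|.
\]
Root a maximal tree at a vertex $u$, and pair each other vertex with the edge leading towards $u$. Each pair contributes $0$ if the edge group is the whole vertex group, and at least $1/2c$ otherwise. Each remaining edge contributes at least $1/c$. For a splitting, therefore, $\eta(P_u)\leq\eta(P)-1/2c$. The recursion thus has depth at most $2cn+1$.

The sizes of the presentations grow only polynomially at each level, so they are all bounded in terms of $n$. All the bounds above can hence be taken to depend on $n$ alone.

At each level we substitute the new graphs of groups into the old one. A finite group whose elements move the base vertex of $T_Y$ by at most $r$ fixes a vertex within distance $r$ of it. So an old edge group is conjugated into a new vertex group by an element whose length is at most a bounded multiple of the greatest length of its members. Each level thus multiplies all lengths, and the number of edges, by a bounded factor. At the end we add the images of the edge groups to the generators of the vertex groups. The vertex groups are then isometrically embedded, and (H1) completes the proof.
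\end{proof}

It remains to compare two such decompositions. As in \cite{DGu}, this is done by slide moves. Write $\iota_e$ for the inclusion of the group of an oriented edge $e$ in the group at its origin. A graph of groups is {\em reduced} if $\iota_e$ is onto only for loops $e$. Suppose that $e$ and $f\neq e,\bar e$ have the same origin, and that $g\,\mathrm{im}(\iota_e)g^{-1}\subseteq\mathrm{im}(\iota_f)$ for some $g$ in the group there. The corresponding {\em slide} moves the origin of $e$ to the other end of $f$, and replaces $\iota_e$ by
\[
a\mapsto\iota_{\bar f}\,\iota_f^{-1}\big(g\,\iota_e(a)g^{-1}\big).
\]
Two reduced finite graphs of groups with finite edge groups, which decompose the same finitely generated group and have the same elliptic subgroups, are related by finitely many slides followed by an isomorphism of graphs of groups. For groups with infinitely many ends this is a case of \cite[Theorem 7.2]{GL}. For the others the reduced tree is a point or a line, and is unique.

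\begin{Lem}\label{lem:final}
Any two isomorphic $n$-hyperbolic groups $G$ and $H$ are related by a short isomorphism.
\end{Lem}

\begin{proof}
Let $\mathbb G$ and $\mathbb H$ be given by Lemma~\ref{lem:dun}. Collapsing boundedly many edges, we may assume that they are reduced. In both, the elliptic subgroups are the finite subgroups and the subgroups of finitely generated one-ended subgroups. So there are slides
\[
\mathbb G=\mathbb G_0\to\mathbb G_1\to\dots\to\mathbb G_k
\]
with $\mathbb G_k$ isomorphic to $\mathbb H$.

The $\mathbb G_i$ have the same vertex groups and edge groups, and the images of their edge maps remain among the generators. There are thus boundedly many possibilities for $\mathbb G_i$. Deleting the slides between repetitions, we may assume that $k$ is bounded. By (H3), the element $g$ in each slide can be replaced by one of bounded length without changing the outcome. Each slide then induces a short isomorphism, and so does their composite.

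The isomorphism from $\mathbb G_k$ to $\mathbb H$ consists of an isomorphism of graphs and of isomorphisms $\psi_v,\psi_e$ of the vertex and edge groups, such that $\psi_v\iota_e$ is conjugate to $\iota_e\psi_e$ whenever $v$ is the origin of $e$. If the group at $v$ is finite, then $\psi_v$ is short. If it is one-ended, then Corollary~\ref{cor:one} allows us to replace $\psi_v$ by a short isomorphism while keeping these conjugacies. By (H3) the conjugating elements can now be chosen of bounded length. The resulting isomorphism of fundamental groups is short.
\end{proof}

Together with (H1), Lemma~\ref{lem:final} gives the first assertion of Theorem~\ref{thm:main}. For the second, take $B$ to be a tower of exponentials, and list all pairs of maps sending the generators of each presentation to words of length at most $B(n)$ in the generators of the other. Dehn's algorithm tests whether such a pair defines mutually inverse homomorphisms. The whole search takes elementary time, and the theorem is proved.

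\section{Comments}\label{sec:comments}

Papasoglu's procedure \cite{Pa} turns any finite presentation of a hyperbolic group into a Dehn presentation. Theorem~\ref{thm:main} therefore contains the decidability theorem of \cite{DGu}, although we make no claim about the time that this preliminary step takes. The proof above uses no limiting $\mathbb R$-trees, no JSJ decompositions and no algorithm for solving equations. For $C'(1/6)$ presentations and for one-relator presentations with torsion no preliminary step is needed, and the bound is elementary in the size of the given presentations.

We have made no attempt to minimise the height of the tower. In particular, the exact complexity of the problem remains to be determined.

\end{document}
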